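\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\pr}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\triv}{\mathrm{triv}}

\title[Canonical models for K-stable big classes]{Canonical models and constant scalar curvature metrics for K-stable big classes}
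\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every big line bundle on a smooth projective variety a canonical family of polarised birational models converging to it. For a K-semistable line bundle, we prove that the stability thresholds converge as well. Thus K-stability of big classes is determined by that of polarised varieties with canonical singularities, and every uniformly K-stable big line bundle is a limit of varieties with constant scalar curvature K\"ahler metrics. We further prove that uniform K-stability forces the big adjoint rings to be finitely generated, which extends a theorem of Xu from the anticanonical class to all big line bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Constant scalar curvature K\"ahler (cscK) metrics on polarised manifolds are now known to be governed by uniform K-stability, through work of Boucksom--Jonsson \cite{BJ3}, Darvas--Zhang \cite{DZ2} and Trusiani \cite{Tru}. Fang--Han--Xia \cite{FHX} and Liu \cite{Liu} have extended the existence theorem to polarised klt varieties.

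Dervan--Reboulet \cite{DR} recently defined uniform K-stability for a big line bundle $L$ on a smooth projective variety $X$. They predicted that it should again be related to cscK metrics, and asked whether it supports a moduli theory. Both problems meet the same obstacle: the section ring of $L$ need not be finitely generated, and $L$ need not have a Zariski decomposition on any birational model \cite{Nak}. There is then no polarised variety to which the existing theory applies. For $L=-K_X$, the case studied in \cite{DZ1,DR0}, Xu \cite{Xu} removed this obstacle by showing that stability forces finite generation. For general $L$ it does not (Example \ref{ex}).

In this article we reduce the general theory to the polarised one. We show that moving the positive part of $L$ by an arbitrarily small amount in the direction of the canonical class always produces an ample model, and that K-stability survives this operation.

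\subsection*{Main results}
Let $X$ be a smooth complex projective variety of dimension $n\ge2$, and let $L$ be a big line bundle. By \cite[Theorem 1.1]{DR}, $(X,L)$ is uniformly K-stable exactly when $\beta_L(\mu)\ge\eps\|\mu\|_L$ for some $\eps>0$ and all divisorial measures $\mu$. The norm $\|\mu\|_L$ includes the asymptotic vanishing orders of $L$ along $\mu$. Subtracting these gives the \emph{intrinsic norm} $\|\mu\|_L^\circ$, which depends only on the section ring, and we set
$$\sigma(X,L)=\inf_\mu\frac{\beta_L(\mu)}{\|\mu\|^\circ_L}.$$
We call $(X,L)$ \emph{K-semistable} if $\sigma(X,L)\ge0$. Uniform K-stability implies $\sigma(X,L)>0$. For nef $L$ the two conditions coincide, and for ample $L$ the number $\sigma$ is the threshold of \cite{BJ2}.

\begin{definition}\label{def:approx}
An \emph{approximation} of $(X,L)$ is a sequence of projective klt birational models $Z_j$ of $X$ with ample $\R$-divisors $L_j$ such that:
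\begin{enumerate}[(i)]
\item for some $\eps_j\to0$, the divisor $(1+\eps_j)L-L_j$ is $\R$-linearly equivalent to an effective divisor on a common resolution;
\item $L_j^n\to\vol(L)$ and $K_{Z_j}\cdot L_j^{n-1}\to K_X\cdot\langle L^{n-1}\rangle$.
\end{enumerate}
\end{definition}

These are Fujita approximations along which the average scalar curvature converges. Such approximations were conjectured to exist by Li \cite{Li} and constructed by Trusiani \cite{Tru}. Our first result gives a canonical choice. For a birational morphism $\pi:Y\to X$ with $Y$ smooth, let $P_Y$ be the positive part of the divisorial Zariski decomposition of $\pi^*L$. We view all section rings as consisting of rational functions, and set
$$R_t=\bigcap_YR(P_Y+tK_Y).$$

\begin{theorem}\label{thm:models}
There is a $t_0>0$ such that, for each $t\in(0,t_0)$, the ring $R_t$ is the section ring of an ample $\R$-divisor $L_t$ on a normal projective birational model $Z_t$ of $X$. For $t$ outside a locally finite subset of $(0,t_0)$, the variety $Z_t$ has canonical singularities. As $t\to0$ through such values, the $(Z_t,L_t)$ form an approximation of $(X,L)$.
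\end{theorem}

No stability is assumed here, and $(Z_t,L_t)$ depends only on the section ring of $L$. Our main result states that these models compute the stability threshold.

\begin{theorem}\label{thm:main}
Every approximation of $(X,L)$ satisfies $\limsup_j\sigma(Z_j,L_j)\le\sigma(X,L)$. If $(X,L)$ is K-semistable, then the approximation of Theorem \ref{thm:models} satisfies
$$\lim_{t\to0}\sigma(Z_t,L_t)=\sigma(X,L).$$
In particular, $(X,L)$ is K-semistable if and only if $\liminf_{t\to0}\sigma(Z_t,L_t)\ge0$.
\end{theorem}

Together with \cite{FHX,Liu}, this gives a birational form of the Yau--Tian--Donaldson correspondence, with no hypothesis on the section ring or base locus of $L$.

\begin{corollary}\label{cor:ytd}
We have $\sigma(X,L)>0$ if and only if $(X,L)$ has an approximation by $\Q$-polarised varieties with canonical singularities which carry singular cscK metrics and whose stability thresholds are bounded below by a positive constant. Such an approximation therefore exists whenever $(X,L)$ is uniformly K-stable.
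\end{corollary}

Uniform K-stability also gives finite generation and metrics for classes on $X$ itself.

\begin{theorem}\label{thm:fg}
Suppose $(X,L)$ is uniformly K-stable. Then the section ring of $L+tK_X$ is finitely generated for every rational $t>0$ such that $L+tK_X$ is big. Moreover, there is a $t_1>0$ such that, for every rational $t$ outside a locally finite subset of $(0,t_1)$, the ample model of $L+tK_X$ is klt and carries a singular cscK metric in its polarisation.
\end{theorem}

For $L=-K_X$, the first assertion is the uniformly stable case of Xu's theorem on a smooth variety. We do not prove that the metrics converge as $t\to0$, and so we do not construct a metric in $c_1(L)$ itself. The converse in Corollary \ref{cor:ytd} uses the lower bound on the thresholds.

The main new ingredient is an inequality of Brunn--Minkowski type (Theorem \ref{thm:convex}): if the mass of a divisorial measure is held fixed, its energy is a \emph{convex} function of the big class. The $\beta$-invariant is a derivative in the direction $K_X$, so convexity carries a lower bound at $L$ forward to $L+tK_X$, simultaneously for all measures. We regard this as an algebraic counterpart of the preservation of scalar curvature lower bounds by the K\"ahler--Ricci flow. The inequality was suggested by its toric case, which is a form of McCann's displacement convexity \cite{McC}.

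Theorem \ref{thm:models} is modelled on the fact that tropical wave fronts of planar convex domains are rational polygons \cite{KS,MS}, and on the attenuation of singularities on surfaces \cite{FJ}. Its proof combines \cite{BCHM} with a version for sub-pairs of Birkar's lower bound on log canonical thresholds \cite{Bir}, namely Proposition \ref{prop:bounded}. Related estimates in bounded degree occur in recent work of Jiao \cite{Jia}. We claim no priority for this tool, but prove it in the form we need.

\section{K-stability and the norm of a measure}

We fix notation, and establish the properties of the norm that will be used throughout.

\subsection{Preliminaries on valuations and volume}
Let $\K=\C(X)$. A \emph{model} is a normal projective variety with function field $\K$. A \emph{valuation} means $v=c\ord_E$, with $c\in\Q_{>0}$ and $E$ a prime divisor on a model. We fix a nonzero rational $n$-form, which determines a divisor $K_Y$ on every model $Y$. If $A_Y$ denotes the log discrepancy, then
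$$\alpha(v)=A_Y(v)+v(K_Y)$$
is independent of the $\Q$-Gorenstein model $Y$.

In this section and the next, $L$ is any big $\R$-Cartier $\R$-divisor on a model. Its section ring $R(L)$ has graded pieces $R(L)_k=\{f\in\K:\dv f+kL\ge0\}$. We write $v(\|L\|)$ for the asymptotic vanishing order, and set
$$P_L(v)=v(L)-v(\|L\|)=\sup\{-v(f)/k:\ k>0,\ 0\ne f\in R(L)_k\}.$$
On a smooth model $Y$ to which $L$ pulls back, $\sum_{E\subset Y}P_L(\ord_E)E$ is the positive part of $L$, and has section ring $R(L)$ \cite{Nak}. We use the following facts on a smooth model.
\begin{enumerate}
\item[(V1)] The volume is locally Lipschitz, and is $C^1$ on the big cone, with derivative $\nabla_H\vol(L)=n\langle L^{n-1}\rangle\cdot H$. The function $\rho(L)=\vol(L)^{1/n}$ is concave on the big cone \cite{BFJ,Laz}.
\item[(V2)] For a prime divisor $E$, the function $r_E(L)=\langle L^{n-1}\rangle\cdot E$ is nonnegative and log-concave on the big cone. It does not decrease when one adds an effective divisor not containing $E$ \cite{BFJ,ELMNP2}.
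\item[(V3)] We have $\vol(L)=\lim n!\,k^{-n}\dim R(L)_k$. For $b\ge0$, we have $\vol(L-bE)=\vol(L)$ if and only if $b\le\ord_E(\|L\|)$ \cite{FKL}.
\item[(V4)] Given $L$ and $H$ on $X$, there is a constant $C$ such that
$$\vol(M+s\pi^*H)\ge M^n+nsM^{n-1}\cdot\pi^*H-Cs^2\qquad(|s|\le1)$$
for every smooth model $\pi:Y\to X$ and every nef $M\le\pi^*L$ \cite[Corollary 3.4]{BFJ}.
\end{enumerate}
For $L$ on a $\Q$-Gorenstein model $Y$ we put
$$\kappa(L)=\nabla_{K_Y}\log\rho(L)=\frac{K_Y\cdot\langle L^{n-1}\rangle}{\vol(L)}.$$

\subsection{The energy of a divisorial measure}
Let $\mu=\xi_0\delta_\triv+\sum_{i=1}^l\xi_i\delta_{v_i}$ be a divisorial probability measure. We always assume that $l\ge1$, that the $v_i$ are distinct, and that $\xi_1,\dots,\xi_l>0$. We write $\xi=(\xi_1,\dots,\xi_l)$, $|\xi|=\sum_{i\ge1}\xi_i$, $A_Y(\mu)=\sum\xi_iA_Y(v_i)$, $\mu(L)=\sum\xi_iv_i(L)$, and so on.

Pull $L$ back to a smooth model on which $v_i=c_i\ord_{E_i}$. For $x\in\R^l$, let $D(x)$ be the smallest effective $\R$-divisor with $v_i(D(x))\ge x_i$ for all $i$, and let $\vol_L(x)=\vol(L-D(x))$. The coefficients of $D(x)$ are convex in $x$, so $\vol_L^{1/n}$ is concave where it is positive. For $\tau\in\R^l$ and $\lambda\in\R$ write $\tau-\lambda=(\tau_i-\lambda)_i$, and set
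$$e_L(\tau)=\int_0^\infty\big(\vol(L)-\vol_L(\tau-\lambda)\big)\,d\lambda.$$

\begin{definition}
A pair $(L,r)$ is \emph{admissible} if $L$ is big, $r>0$ and $r^n|\xi|\le\vol(L)$. For such a pair, the \emph{energy} of $\mu$ is
$$G_\mu(L,r)=\sup_{\tau\in\R^l}\big\{\langle\xi,\tau\rangle-r^{-n}e_L(\tau)\big\}.$$
The \emph{norm} is $\|\mu\|_L=G_\mu(L,\rho(L))$, and the \emph{intrinsic norm} is $\|\mu\|^\circ_L=\|\mu\|_L-\mu(\|L\|)$.
\end{definition}

The admissible pairs form a convex cone, on which $G_\mu$ is homogeneous of degree one. The norm is that of \cite{DR}, written with weight $0$ at the trivial valuation and weight $-\tau_i$ at $v_i$. For ample $L$ it is the norm of Boucksom--Jonsson \cite[Theorem 7.13]{BJ1}.

Call $i$ \emph{active} at $x$ if $x_i>0$ and $x_i/c_i>x_j/c_j$ for all $j\ne i$ with $E_j=E_i$. Put $f_i(x)=nc_i^{-1}r_{E_i}(L-D(x))$ if $i$ is active and $L-D(x)$ is big, and $f_i(x)=0$ otherwise. From (V1), (V2) and the convexity of $D$ we obtain the following.
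\begin{enumerate}[(a)]
\item If $x\le x'$ and $x_i=x_i'$, then $f_i(x)\ge f_i(x')$.
\item The function $f_i$ is log-concave jointly in $(L,x)$. The set where it is positive is open, and it is continuous there.
\item Let $x(\lambda)$ be a piecewise affine path whose coordinates have slope $0$ or $-1$. Outside a finite set, the derivative of $\vol_L(x(\lambda))$ is the sum of the $f_i(x(\lambda))$ over the coordinates of slope $-1$.
\end{enumerate}
For (c), note that $c_i\ne c_j$ when $i\neq j$ and $E_i=E_j$. Hence a moving coordinate ties with another for only finitely many $\lambda$.

The next result is a form of the Calabi--Yau theorem of \cite{DR}. Uniqueness and the formula through restricted volumes are due to Reboulet--Wu \cite{RW}. We include a proof in our notation.

\begin{lemma}\label{lem:max}
Let $\cT_L$ be the compact set of $\tau\in\R_{\ge0}^l$ with $L-D(\tau)$ pseudoeffective. If $(L,r)$ is admissible, exactly one $\tau\in\cT_L$ attains the supremum defining $G_\mu(L,r)$. It satisfies
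\begin{equation}\label{eq:EL}
\int_0^\infty f_i(\tau-\lambda)\,d\lambda=r^n\xi_i,\qquad
r^nG_\mu(L,r)=\sum_i\int_0^\infty(\tau_i-\lambda)f_i(\tau-\lambda)\,d\lambda.
\end{equation}
\end{lemma}

\begin{proof}
Given $\tau$, let $\lambda_0=\inf\{\lambda\ge0:\vol_L(\tau-\lambda)>0\}$. By admissibility, replacing $\tau$ with $\tau-\lambda_0$ does not decrease the functional. Neither does replacing negative entries by zero. So the supremum is attained on $\cT_L$. For $\tau\in\cT_L$ and $\lambda>0$ we have $D(\tau-\lambda)\le(1-\eta)D(\tau)$ for some $\eta>0$, so $L-D(\tau-\lambda)$ is big.

For all but finitely many $\lambda$, the partial derivatives of $\vol_L$ at $\tau-\lambda$ are the $-f_i$. Differentiating under the integral at a maximiser gives the first identity. The second follows, since integration by parts gives $e_L(\tau)=\sum_i\int_0^\infty\lambda f_i(\tau-\lambda)\,d\lambda$.

Suppose $\tau,\tau'\in\cT_L$ are maximisers with $c=\max_i(\tau_i'-\tau_i)>0$. Let $I$ be the set of indices attaining this maximum, and choose $\delta\in(0,c)$ with $\tau_j'+\delta\le\tau_j+c$ for $j\notin I$. For $i\in I$, property (a) gives
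$$r^n\xi_i=\int_0^\infty f_i(\tau'-\lambda)\,d\lambda\ge\int_0^\infty f_i(\tau+c-\lambda)\,d\lambda\ge\int_c^\infty f_i(\tau+c-\lambda)\,d\lambda=r^n\xi_i.$$
Thus, almost everywhere, $g(\lambda)=\sum_{i\in I}f_i(\tau'-\lambda)$ equals $\sum_{i\in I}f_i(\tau+c-\lambda)$. Moreover its essential support has infimum $\lambda_*\ge c$.

Put $y=\lambda_*-\delta/2>0$. For $\lambda\in[y,y+\delta]$ let $x_i(\lambda)=\tau'_i-\lambda$ if $i\in I$, and $x_i(\lambda)=\tau_i'-y$ otherwise. Then $\tau'-\lambda\le x(\lambda)\le\tau+c-\lambda$, so by (a) and (c) the derivative of $\vol_L(x(\lambda))$ is $g$. The positive concave function $\vol_L(x(\lambda))^{1/n}$ is therefore constant on $[y,\lambda_*]$ and larger at $y+\delta$, which is impossible.
\end{proof}

The sets $\cT_L$ are locally uniformly bounded, so $G_\mu$ is continuous. If $\tau$ is the maximiser for $(L,\rho(L))$, we write $J_L(\mu)=e_L(\tau)/\vol(L)$.

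\begin{lemma}\label{lem:diff}
Let $\tau$ be this maximiser. The two-sided derivative $\nabla_H\|\mu\|_L$ exists, is linear in $H$, and equals $-\nabla_H\big(e_L(\tau)/\vol(L)\big)$ with $\tau$ held fixed. Moreover
$$\|\mu\|_L^\circ>0,\qquad 0\le J_L(\mu)\le n2^n\|\mu\|^\circ_L.$$
\end{lemma}

\begin{proof}
Let $\Phi(s,\cdot)$ be the functional defining $\|\mu\|_{L+sH}$, and let $\tau_s$ be its maximiser. By uniqueness, $\tau_s\to\tau$ as $s\to0$. We have
$$\Phi(s,\tau)-\Phi(0,\tau)\le\|\mu\|_{L+sH}-\|\mu\|_L\le\Phi(s,\tau_s)-\Phi(0,\tau_s).$$
Since $L-D(\tau-\lambda)$ is big for $\lambda>0$, (V1) and dominated convergence show that both outer terms are $s\,\partial_s\Phi(0,\tau)+o(s)$. This proves the first statement.

Let $\nu=(v_i(\|L\|))_i$, so that $\vol_L(\nu)=\vol(L)$. Then $e_L(\nu+s)=o(s)$ as $s\to0^+$, and testing the supremum at $\nu+s$ gives $\|\mu\|^\circ_L>0$.

Finally write $\vol_L(\tau-\lambda)=(1-z(\lambda))^n\vol(L)$ with $z\in[0,1]$. By concavity,
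$$e_L\big(\tfrac{\tau+\nu}2\big)\le\tfrac12\vol(L)\int_0^\infty\big(1-(1-z/2)^n\big)\,d\lambda.$$
We test the supremum at $(\tau+\nu)/2$ and use $\langle\xi,\tau-\nu\rangle=\|\mu\|^\circ_L+J_L(\mu)$. This yields
$$\|\mu\|^\circ_L\ge\int_0^\infty\big((1-z/2)^n-(1-z)^n\big)\,d\lambda\ge2^{-n}\int_0^\infty z\,d\lambda\ge\frac{J_L(\mu)}{n2^n}.$$
\end{proof}

\subsection{Stability thresholds}
For $L$ on a $\Q$-Gorenstein model $Y$ we set
$$\beta_L(\mu)=A_Y(\mu)+\nabla_{K_Y}\|\mu\|_L,\qquad\sigma(Y,L)=\inf_\mu\frac{\beta_L(\mu)}{\|\mu\|^\circ_L}.$$
By Lemma \ref{lem:diff}, $\beta_L$ agrees with the invariant of \cite{DR}, which is defined by a left derivative. Writing $\Psi(L)=\|\mu\|_L-\mu(L)$, we have
\begin{equation}\label{eq:Psi}
\|\mu\|_L^\circ=\Psi(L)+P_L(\mu),\qquad\beta_L(\mu)=\alpha(\mu)+\nabla_{K_Y}\Psi(L).
\end{equation}

\begin{lemma}\label{lem:compare}
Let $L$ and $L'$ be big, on possibly different models, with $R(L')\subset R(L)$. Let $T$ bound $v_i(\dv f+kL)/k$ for all $i$, all $k>0$ and all nonzero $f\in R(L)_k$. Then
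$$|\Psi(L')-\Psi(L)|\le T\big(1-\vol(L')/\vol(L)\big).$$
If $R(L')=R(L)$ and both models are $\Q$-Gorenstein, then $L$ and $L'$ have the same invariants $\|\mu\|^\circ$, $\beta(\mu)$, $\kappa$ and $\sigma$.
\end{lemma}

\begin{proof}
Let $V,V'$ be the volumes and $d_i=v_i(L)-v_i(L')$. The numbers $\vol_L(x)$ and $\vol_{L'}(x-d)$ count the elements of $R(L)_k$ and $R(L')_k$ satisfying the same conditions $v_i(f)\ge k(x_i-v_i(L))$. Hence $0\le\vol_L(x)-\vol_{L'}(x-d)\le V-V'$, and so
$$|\vol_L(x)/V-\vol_{L'}(x-d)/V'|\le1-V'/V.$$
Both ratios equal $1$ when $x\le0$. Now $\Psi(L)+\mu(L)$ and $\Psi(L')+\mu(L)$ are the suprema of $\langle\xi,\tau\rangle-e_L(\tau)/V$ and $\langle\xi,\tau\rangle-e_{L'}(\tau-d)/V'$. By Lemma \ref{lem:max}, both are attained where $\max\tau_i\le T$. The estimate follows.

For the second statement we use \eqref{eq:Psi}. Adding an effective exceptional divisor to a pullback does not change the section ring. So the derivatives of $\Psi$ and $\vol$ vanish in exceptional directions, and all four invariants are preserved by pullback. We may thus assume that both divisors lie on one smooth model, and that $L'\le L$ is the positive part of $L$. Then $R(L'+sH)\subset R(L+sH)$. The difference of the volumes is nonnegative, is $C^1$ and vanishes at $s=0$, so it is $o(s)$. By the estimate, the derivatives of $\Psi$ agree too.
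\end{proof}

We use the following known results for a projective klt variety $Z$. A \emph{singular cscK metric} is a positive current with continuous local potentials which is a cscK metric on $Z_{\rm reg}$.

\begin{theorem}\label{thm:known}
The function $\sigma(Z,\cdot)$ is continuous on the ample cone. If $M$ is an ample $\Q$-divisor with $\sigma(Z,M)>0$, then $c_1(M)$ contains a singular cscK metric.
\end{theorem}

Continuity is proved in \cite{BJ2}, as is the fact that $\sigma>0$ implies uniform K-stability. Uniform K-stability implies coercivity of the Mabuchi functional by \cite[Appendix A]{FHX}, applied with trivial group and weights. Coercivity gives the metric by \cite[Theorem 1.1]{Liu}. We need Theorem \ref{thm:known} only for the assertions about metrics.

\section{A convexity theorem}

Throughout this section we work with $\R$-divisors on a smooth model $Y$, and write $K=K_Y$ and $A=A_Y$.

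\subsection{Convexity of the energy}

\begin{theorem}\label{thm:convex}
For every divisorial measure $\mu$, the function $G_\mu$ is convex on the cone of admissible pairs.
\end{theorem}

The idea is to express the energy as the minimum of a transport cost, and then to interpolate between minimisers. We begin with the lower bound on the cost.

\begin{lemma}\label{lem:dual}
Let $(L,1)$ be admissible and $\tau\in\R^l$. Suppose $g_i$ are measurable functions on $(0,\infty)$ with $0\le g_i(\lambda)\le f_i(\tau-\lambda)$ and $\int g_i=\xi_i$. Then
$$G_\mu(L,1)\le\sum_i\int_0^\infty(\tau_i-\lambda)g_i(\lambda)\,d\lambda.$$
\end{lemma}

\begin{proof}
Fix $x\in\R^l$. The function $\vol_L(\tau-\lambda)-\vol_L(\max\{\tau-\lambda,x\})$ is nonnegative, and equals $\vol(L)-\vol_L(x)$ for large $\lambda$. By (a) and (c), its derivative is at least the sum of the $f_i(\tau-\lambda)$ over those $i$ with $\tau_i-\lambda<x_i$. Hence
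$$\vol(L)-\vol_L(x)\ge\sum_i\int_{\{\lambda>0\,:\,\tau_i-\lambda<x_i\}}g_i(\lambda)\,d\lambda.$$
Take $x=\tau'-u$ and integrate over $u>0$. For every $\tau'$ we obtain
$$e_L(\tau')\ge\sum_i\int_0^\infty\max\{\tau_i'-\tau_i+\lambda,0\}\,g_i\,d\lambda\ge\langle\xi,\tau'\rangle-\sum_i\int_0^\infty(\tau_i-\lambda)g_i\,d\lambda,$$
which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Since $G_\mu(L,r)=rG_\mu(L/r,1)$ is continuous, it suffices to prove midpoint convexity of $G_\mu(\cdot,1)$. Let $(L_0,1)$ and $(L_1,1)$ be admissible, with maximisers $\tau^0$ and $\tau^1$. Put $L=(L_0+L_1)/2$ and $\tau=(\tau^0+\tau^1)/2$.

Fix $i$. Let $\phi_k(\lambda)=f_i(\tau^k-\lambda)$, computed for $L_k$, and let $\phi(\lambda)=f_i(\tau-\lambda)$, computed for $L$. By (b), the set of $\lambda>0$ with $\phi_k(\lambda)>0$ is an open interval, on which $\phi_k$ is continuous. By \eqref{eq:EL}, the function $\lambda\mapsto\int_0^\lambda\phi_k$ maps this interval onto $(0,\xi_i)$. Its inverse $\Lambda_k$ satisfies $\Lambda_k'=1/\phi_k(\Lambda_k)$. For $\Lambda=(\Lambda_0+\Lambda_1)/2$, property (b) gives
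$$\phi(\Lambda)\Lambda'\ge\sqrt{\phi_0(\Lambda_0)\phi_1(\Lambda_1)}\cdot\frac12\left(\frac1{\phi_0(\Lambda_0)}+\frac1{\phi_1(\Lambda_1)}\right)\ge1.$$
The image of Lebesgue measure under $\Lambda$ therefore has a density $g_i\le\phi$ of mass $\xi_i$, and
$$\int(\tau_i-\lambda)g_i\,d\lambda=\int_0^{\xi_i}(\tau_i-\Lambda(u))\,du=\frac12\sum_{k=0,1}\int(\tau^k_i-\lambda)\phi_k\,d\lambda.$$
Summing over $i$, Lemma \ref{lem:dual} and \eqref{eq:EL} give $G_\mu(L,1)\le\frac12(G_\mu(L_0,1)+G_\mu(L_1,1))$.
\end{proof}

\begin{corollary}\label{cor:tangent}
If $L$ is big and $(L+H,r)$ is admissible, then
$$G_\mu(L+H,r)\ge\|\mu\|_L+\nabla_H\|\mu\|_L+nJ_L(\mu)\,\frac{r-\rho(L)-\nabla_H\rho(L)}{\rho(L)}.$$
\end{corollary}

\begin{proof}
Let $r_s=(1-s)\rho(L)+sr$. The function $g(s)=G_\mu(L+sH,r_s)$ is convex on $[0,1]$, so $g(1)\ge g(0)+g'(0^+)$. If $\tau$ is the maximiser at $s=0$, then $g(s)\ge\langle\xi,\tau\rangle-r_s^{-n}e_{L+sH}(\tau)$, with equality at $s=0$. Differentiating this lower bound and comparing with Lemma \ref{lem:diff} gives the result.
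\end{proof}

\subsection{K-stability in the canonical direction}
Fix a big $L$ and $t>0$ such that $L+tK$ is big. Write $\rho_0,\kappa_0$ and $\rho_t,\kappa_t$ for the invariants of $L$ and $L+tK$. Concavity of $\rho$ gives
\begin{equation}\label{eq:rho}
\rho_t\le\rho_0(1+t\kappa_0),\qquad\rho_0\le\rho_t(1-t\kappa_t).
\end{equation}
In particular $1+t\kappa_0>0$ and $\kappa_t\le\kappa_0/(1+t\kappa_0)$.

For $b\in(0,1]$ let $\mu_b=b\mu+(1-b)\delta_\triv$, so that $G_{\mu_b}(\cdot,r)=b\,G_\mu(\cdot,b^{1/n}r)$. Apply Corollary \ref{cor:tangent} to $\mu_b$ with $H=tK$ and $r=\rho_0(1+t\kappa_0)$. The last term vanishes, and we find
\begin{equation}\label{eq:forward}
tA(\mu)+G_\mu\big(L+tK,\,b^{1/n}\rho_0(1+t\kappa_0)\big)\ge b^{-1}\big(\|\mu_b\|_L+t\beta_L(\mu_b)\big)
\end{equation}
whenever $b^{1/n}\rho_0(1+t\kappa_0)\le\rho_t$. We use this first with $b\to0$, and then with $b$ as large as this condition allows.

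\begin{proposition}\label{prop:base}
Suppose $\beta_L(\mu)\ge\eps\|\mu\|_L$ for all $\mu$, where $\eps\ge0$. Then every valuation $v$ satisfies
$$tA(v)+v(\|L+tK\|)\ge(1+t\eps)\,v(\|L\|).$$
\end{proposition}

\begin{proof}
Take $\mu=\delta_v$ in \eqref{eq:forward}. The right-hand side is at least $(1+t\eps)v(\|L\|)$. For $M=L+tK$, the nondecreasing function $e_M(\tau)$ is positive when $\tau>v(\|M\|)$, by (V3). Since $\cT_M$ is bounded, it follows that $\limsup_{r\to0}G_\mu(M,r)\le v(\|M\|)$. Now let $b\to0$.
\end{proof}

\begin{theorem}\label{thm:flow}
If $\sigma=\sigma(Y,L)\ge0$, then
$$\sigma(Y,L+tK)\ge\frac{\sigma}{1+t\sigma}-n^22^n\left(\frac{\kappa_0}{1+t\kappa_0}-\kappa_t\right).$$
\end{theorem}

\begin{proof}
Put $r=\rho_t/(1+t\kappa_0)$ and $b=(r/\rho_0)^n$, so that $b\le1$ by \eqref{eq:rho}. Given $\mu$, set
$$q=A(\mu)+t^{-1}\big(\|\mu\|_{L+tK}-G_\mu(L,r)\big).$$
Since $G_\mu(L,r)=b^{-1}\|\mu_b\|_L$, inequality \eqref{eq:forward} gives
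$$q\ge b^{-1}\beta_L(\mu_b)\ge\sigma\big(G_\mu(L,r)-\mu(\|L\|)\big).$$
By Proposition \ref{prop:base} with $\eps=0$,
$$G_\mu(L,r)-\mu(\|L\|)=\|\mu\|_{L+tK}+tA(\mu)-\mu(\|L\|)-tq\ge\|\mu\|^\circ_{L+tK}-tq.$$
Hence $q\ge\sigma(1+t\sigma)^{-1}\|\mu\|_{L+tK}^\circ$. On the other hand, Corollary \ref{cor:tangent} applied at $L+tK$ with $H=-tK$ gives
$$\beta_{L+tK}(\mu)\ge q-nJ_{L+tK}(\mu)\left(\frac{\kappa_0}{1+t\kappa_0}-\kappa_t\right).$$
The bracket is nonnegative, so we conclude by the bound on $J$ in Lemma \ref{lem:diff}.
\end{proof}

The constant in Theorem \ref{thm:flow} does not depend on $Y$. This is essential, as we will let $Y$ vary with $t$.

\section{Canonical models of a big line bundle}

We return to a big Cartier divisor $L$ on $X$, and prove Theorem \ref{thm:models}. The main point is that the intersection defining $R_t$ is attained on a single model.

\subsection{Log discrepancies in bounded degree}
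Fix a finite morphism $\varphi:X\to\pr^n$, and let $H$ be the pullback of the hyperplane at infinity. We take $dx_1\wedge\dots\wedge dx_n$ as our rational $n$-form. We use three standard facts. The restriction of a valuation to a finitely generated subfield is a valuation or is trivial \cite[Lemma 4.1]{BHJ}. By the ramification formula, $\alpha$ is unchanged when a valuation is extended to a finite field extension. Finally, a hypersurface of degree $d$ in $\pr^n$ has log canonical threshold at least $1/d$, so
\begin{equation}\label{eq:izumi}
|w(f)|\le\deg(f)\,A_{\pr^n}(w)\qquad(0\ne f\in\C[x_1,\dots,x_n]).
\end{equation}

For a nonzero finite-dimensional subspace $\ff\subset\K$, put $w(\ff)=\min_{f\in\ff}w(f)$. We say that a function $\theta$ on valuations has \emph{degree at most $C$} if
$$\theta(w)=\alpha(w)+\frac{w(\fg)-w(\ff)}m$$
for nonzero subspaces $\ff,\fg\subset H^0(X,dH)$ and positive integers $d,m$ with $d\le Cm$. If instead $\ff,\fg\subset H^0(X,mB)$ for a fixed effective divisor $B$, then the degree is bounded in terms of $B$. Indeed, we may multiply both spaces by the $m$th power of a fixed function. In particular $A_X$ has finite degree, as $K_X$ is a difference of free divisors.

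\begin{proposition}\label{prop:bounded}
Given $C\ge1$ and $\eps\in(0,1)$, there is an $N$ with the following property. If $\theta$ has degree at most $C$ and $\theta(v)\le0$ for some valuation $v$, then there is a $\Z$-valued valuation $w$ with $A_X(w)\le N$ and $\theta(w)\le\eps$.
\end{proposition}

We will eliminate one variable at a time, using the following observation.

\begin{lemma}\label{lem:symmetric}
Let $g_i$ and $f_{il}$ be finitely many elements of an algebraic closure of $\C(x_1,\dots,x_s)$, such that for each $i$ some $f_{il}$ is nonzero. Suppose that the polynomial
$$Q=\prod_i\Big(\sum_lu_lf_{il}+Tg_i\Big)$$
in the indeterminates $u_l,T$ has coefficients in $\C[x_1,\dots,x_s]$ of degree at most $e$. For a valuation $w$ extended to the algebraic closure, put $h_i(w)=w(g_i)-\min_lw(f_{il})$. Suppose $\min_ih_i(v)$ is finite and is attained by exactly $p$ indices. Then there are nonzero spaces $\ff',\fg'$ of polynomials of degree at most $e$ with
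$$w(\fg')-w(\ff')\ge p\min_ih_i(w)$$
for all $w$, and with equality at $v$.
\end{lemma}

\begin{proof}
Write $Q=\sum Q_kT^k$. Let $\ff'$ and $\fg'$ be spanned by the coefficients of $Q_0$ and $Q_p$ respectively. For the Gauss extension of $w$ to the variables $u_l$, the left-hand side is $w(Q_p/Q_0)$. Now $Q_p/Q_0$ is the $p$th elementary symmetric function of elements of value $h_i(w)$. At $v$, exactly one of its terms has minimal value.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounded}]
\emph{Step 1: reduction to $\pr^n$.} Choose $g\in\fg$ with $v(g)=v(\fg)$. Apply Lemma \ref{lem:symmetric} to the conjugates over $\C(x)$ of $g$ and of a basis of $\ff$. We obtain a function $\theta'(w)=\alpha(w)+(w(\fg')-w(\ff'))/(pm)$ on $\pr^n$ of degree at most $C\deg\varphi$, which is nonpositive at the restriction of $v$. Every valuation $w'$ of $\C(x)$ has an extension $w$ to $\K$ with $\theta(w)\le\theta'(w')$. Moreover $A_X(w)\le A_{\pr^n}(w')$, and $(\deg\varphi)!\,w$ is $\Z$-valued if $w'$ is. We may therefore assume $X=\pr^n$. We argue by induction on $n$, the case $n=0$ being empty.

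\emph{Step 2: normalisation.} After changing the affine chart, which increases $C$ by at most $n+1$, we may assume that $v$ is centred on $\C^n$. Choose $g$ as above, and choose $f_1,\dots,f_k\in\ff$ such that any $\dim\ff$ of them form a basis. For any $w$, fewer than $\dim\ff$ of them have $w(f_j)>w(\ff)$. Thus
$$\theta_1(w)=\alpha(w)+\frac{w(g^k)-w(f_1\cdots f_k)}{km}$$
satisfies $\theta_1(v)\le0$, and $\theta\le\theta_1+2Ck^{-1}\dim\ff\cdot A_{\pr^n}$ by \eqref{eq:izumi}. The degree of $\theta_1$ is at most $C$, and $k$ may be arbitrarily large. So it suffices to treat the case
$$\theta(w)=\alpha(w)+\frac{w(g)-w(f)}m$$
with $f,g$ coprime. After a linear change of coordinates, each of $f,g$ is monic in $y=x_n$, of degree equal to its total degree. Let $d=\deg f\le Cm$.

If an irreducible factor $F$ of $f$ has multiplicity at least $(1-\eps)m$, we take $w=\ord_F$. So assume that all multiplicities are smaller. Then $\theta(\ord_F)>0$ for every irreducible polynomial $F$, and hence $v$ is nontrivial on $\K'=\C(x_1,\dots,x_{n-1})$.

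Let $w$ be a valuation of $\K'$, extended to $\overline{\K'}$. For $b\in\overline{\K'}$ and $r\in\Q$, the disc $\{z:w(z-b)\ge r\}$ defines the valuation $w_{b,r}(\sum a_k(y-b)^k)=\min_k(w(a_k)+kr)$. Every valuation of $\K'(y)$ lying over $w|_{\K'}$ arises in this way. Since $w_{b,r}$ is monomial in $y-b$ over $\K'(b)$, we have $\alpha(w_{b,r})=\alpha(w)+r$. Counting roots with multiplicity,
\begin{equation}\label{eq:disc}
\theta(w_{b,r})=\alpha(w)+r+\frac1m\sum_{g(z)=0}\min\{r,w(z-b)\}-\frac1m\sum_{f(z)=0}\min\{r,w(z-b)\}.
\end{equation}

\emph{Step 3: eliminating $y$.} We now write $v$ for its restriction to $\K'$, extended to $\overline{\K'}$. All roots of $f$ and $g$ satisfy $v\ge0$. Let $\theta_0\le0$ be the infimum of $\theta(v_{b,r})$ over $v(b)\ge0$ and $r\ge0$. At $r=0$ the value is $\alpha(v)>0$. The slope in $r$ is positive on discs containing no root of $f$, and also on small discs about a root of $f$. Hence the infimum is attained at $v_{z_1,r_1}$, for a root $z_1$ of $f$ and some $r_1>0$. We take $r_1$ minimal. Let $j$ be the number of roots of $g$ in this disc, and put $\nu=m+j$. The left slope at $r_1$ is negative, so the disc contains more than $\nu$ roots of $f$.

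For any $w$ and any root $z$ of $f$, set
$$h_z(w)=w(g^{(j)}(z))-\max_r\big(w_{z,r}(f)-\nu r\big),$$
where derivatives are taken in $y$. The maximum is attained when $r$ is the $(\nu+1)$th largest of the numbers $w(z-z')$, with $z'$ running over the roots of $f$. This value is finite, and the corresponding disc contains more than $m$ roots. Since $w_{z,r}(g)\le w(g^{(j)}(z))+jr$, we have
\begin{equation}\label{eq:upper}
m\,\theta(w_{z,r})\le m\,\alpha(w)+w(g^{(j)}(z))+\nu r-w_{z,r}(f).
\end{equation}
The right-hand side is convex in $r$, with minimum $m\alpha(w)+h_z(w)$.

For $w=v$ this minimum is attained at some $r\ge0$, so $\alpha(v)+h_z(v)/m\ge\theta_0$ for every root $z$. If $z$ lies in the minimising disc, then \eqref{eq:upper} is an equality at $r_1$, by the Newton polygon of $g$. For these roots $\alpha(v)+h_z(v)/m=\theta_0$. Thus $\min_zh_z(v)$ is attained by $p>m$ roots.

Let $q=d!$. We have $w_{z,r}(f)=\min_k(w(f^{(k)}(z))+kr)$, so by linear programming duality
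$$q\max_r\big(w_{z,r}(f)-\nu r\big)=\min_lw(F_l(z)).$$
Here $F_l$ runs over the products $(f^{(k_1)})^{q_1}(f^{(k_2)})^{q_2}$ with $k_1,k_2\le d$, $q_1+q_2=q$ and $q_1k_1+q_2k_2=q\nu$. Apply Lemma \ref{lem:symmetric} to the elements $g^{(j)}(z)^q$ and $F_l(z)$. As $f$ is monic of total degree $d$, we may take $e=dqCm\le qC^2m^2$. Then
$$\theta'(w)=\alpha(w)+\frac{w(\fg')-w(\ff')}{pqm}$$
has degree at most $C^2$ on $\pr^{n-1}$, and $\theta'(v)=\theta_0\le0$.

Choose an integer $k_0\ge2C(1+C)/\eps$, and put $\eps'=\eps/(2Ck_0)$. By induction there is a $\Z$-valued $w$ on $\K'$ with $\theta'(w)\le\eps'$ and $A_{\pr^{n-1}}(w)\le N'$, where $N'$ depends only on $n$, $C$ and $\eps$. By \eqref{eq:upper}, some disc $(z,r)$ containing more than $m$ roots of $f$ satisfies $\theta(w_{z,r})\le\eps'$. Moreover $r=w(z-z')$ for some root $z'$.

\emph{Step 4: rounding.} By \eqref{eq:izumi}, every root of $f$ has value at least $-N'$. So $r\ge-N'$. The product of the differences over all ordered pairs of unequal roots, taken with multiplicity, is a nonzero polynomial of degree at most $d^2$. Its value is thus at most $d^2N'$. By the bound on multiplicities, at least $\eps m^2$ of these pairs lie in our disc. Hence $\eps m^2(r+N')\le2d^2N'$, and $r$ is bounded in terms of $n$, $C$ and $\eps$.

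The disc has at most $d/m\le C$ Galois conjugates over the henselisation of $\K'$ at $w$. Its stabiliser therefore corresponds to an extension of degree at most $C$, whose ramification index we call $e_0$. The mean $b$ of the conjugates of $z$ over this extension belongs to the extension. It also lies in the disc, because the residue characteristic is zero. By Dirichlet's theorem there are $\ell\in\{1,\dots,k_0\}$ and $r'\in\ell^{-1}\Z$ with $\ell|r-r'|\le1/k_0$. The valuation $\tilde w=e_0\ell\,w_{b,r'}$ is $\Z$-valued on $\K'(y)$. The slopes in \eqref{eq:disc} have absolute value at most $1+C$, so
$$\theta(\tilde w)\le Ck_0\eps'+C(1+C)/k_0\le\eps.$$
Finally,
$$A_{\pr^n}(w_{b,r'})=\alpha(w)+r'-(n+1)\min\{0,w(x_1),\dots,w(x_{n-1}),w(b),r'\}.$$
Here $\alpha(w)\le N'$, the values $w(x_i)$ and $w(b)$ are at least $-N'$, and $r'$ is bounded. This bounds $A_{\pr^n}(\tilde w)$ and completes the induction.
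\end{proof}

\begin{corollary}\label{cor:gap}
For each $C$ there is a $\delta>0$ such that, if $\theta$ has degree at most $C$ and $\theta(\ord_E)\ge1$ for all prime divisors $E$ over $X$, then $\theta\ge\delta A_X$.
\end{corollary}

\begin{proof}
For rational $\delta\in(0,\frac12]$, the function $(\theta-\delta A_X)/(1-\delta)$ has degree bounded independently of $\theta$ and $\delta$. Let $N$ be given by Proposition \ref{prop:bounded} for this bound and $\eps=\frac12$, and take $\delta<1/(2N)$. If $\theta(v)\le\delta A_X(v)$ for some $v$, we obtain a $\Z$-valued $w$ with $\theta(w)\le\frac12+\delta N<1$. This is a contradiction.
\end{proof}

\subsection{Construction of the models}
Write $P=P_L$. On any model $W$ put $P_W=\sum_{E\subset W}P(\ord_E)E$. Since $R(L)\subset R(P_W)$, we have $v(P_W)\ge P(v)$ whenever $P_W$ is $\R$-Cartier. The degree $k$ part of $R_t$ is defined by the conditions
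\begin{equation}\label{eq:Rt}
v(f)+k\big(P(v)+t(\alpha(v)-1)\big)\ge0\qquad\text{for all }v=\ord_E.
\end{equation}
Let $Y_k\to X$ be a resolution of $|kL|$, and let $kM_k$ be the moving part. Then $v(M_k)\le P(v)$, and $v(K_{Y_k})\le\alpha(v)-1$ for $v=\ord_E$. Hence
\begin{equation}\label{eq:sandwich}
R(M_k+tK_{Y_k})\subset R_t\subset R(L+tK_X).
\end{equation}
We fix $t_0>0$ such that, for some $k$, the divisor $M_k+tK_{Y_k}$ is big for all $t\in[0,t_0]$.

\begin{lemma}\label{lem:mult}
There is an effective divisor $H_0$ on $X$ such that, for every $\eta>0$, there exist:
\begin{enumerate}[(i)]
\item a smooth model $\pi:Y\to X$ and a semiample $\Q$-divisor $M\le\pi^*(L+H_0)$ with $P(v)\le v(M)\le P(v)+\eta A_X(v)$ for all $v$;
\item an effective $\Q$-divisor $\Gamma=L+k^{-1}\dv f$ with $v(\Gamma)\le v(\|L\|)+\eta A_X(v)$ for all $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The asymptotic multiplier ideals $\cJ_k=\cJ(\|kL\|)$ satisfy
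$$k\,v(\|L\|)-A_X(v)\le v(\cJ_k)\le k\,v(\|L\|).$$
Moreover $\cJ_k(kL+H_0)$ is globally generated for a fixed effective ample $H_0$; see \cite[Section 11.2]{Laz} and \cite{ELMNP1}. Let $F_k$ be the divisor of $\cJ_k$ on a log resolution $Y$. For any fixed effective divisor $F$ on $X$, the ratio $v(F)/A_X(v)$ is bounded. So $M=\pi^*L+k^{-1}(\pi^*H_0-F_k)$ satisfies (i) for large $k$.

A general $S\in|kM|$ is smooth, so $v(S)\le A_Y(v)\le A_X(v)$. Write $k_1L\sim H_0+F$ with $F$ effective. Then $\Gamma=(k+k_1)^{-1}(\pi_*(S+F_k)+F)$ satisfies (ii) for large $k$.
\end{proof}

For a $\Q$-factorial model $W$ and $c>0$, set
$$\theta_{W,c}(v)=\alpha(v)-v(K_W+cP_W)+cP(v).$$
This is nonincreasing in $c$, and equals $1$ on prime divisors of $W$.

\begin{proposition}\label{prop:W}
For every integer $c>1/t_0$ there is a $\Q$-factorial model $W$ such that $\theta_{W,c}(\ord_E)\ge1$ for all prime divisors $E$ over $X$, and such that $(W,\Delta)$ is klt for some effective $\Delta\sim_\R cP_W$.
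\end{proposition}

\begin{proof}
Take $M$ and $\Gamma=L+k^{-1}\dv f$ from Lemma \ref{lem:mult}, with $\eta$ to be chosen. Since $M\ge P_Y$, the divisor $K_Y+cM$ is big by \eqref{eq:sandwich}. As $M$ is big and semiample, \cite{BCHM} gives a $\Q$-factorial minimal model $Y\dashrightarrow W_0$ on which $K_{W_0}+cM_{W_0}$ is semiample. By the negativity lemma,
$$\theta(v):=\alpha(v)-v(K_{W_0}+cM_{W_0})+c\,v(M)\ge\alpha(v)-v(K_Y)=A_Y(v).$$
For divisible $m$, the function $\theta$ is defined by the spaces $\fg=H^0(Y,m(K_Y+cM))$ and $\ff=H^0(Y,mcM)$. Since $M\le\pi^*(L+H_0)$, its degree is bounded independently of $\eta$. Corollary \ref{cor:gap} gives $\theta\ge\delta A_X$ with $\delta$ independent of $\eta$. We now take $\eta<\delta/(2c)$.

From $P_{W_0}\le M_{W_0}$ we obtain $\theta_{W_0,c}\ge\theta-c\eta A_X$. The divisor $\Delta_0=c(P_{W_0}+k^{-1}\dv f)$ is effective, and
\begin{equation}\label{eq:klt}
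A_{W_0,\Delta_0}(v)=\theta_{W_0,c}(v)-c\big(v(\Gamma)-v(\|L\|)\big)\ge(\delta-2c\eta)A_X(v).
\end{equation}
Thus $(W_0,\Delta_0)$ is klt. Any $E$ with $\theta_{W_0,c}(\ord_E)<1$ is exceptional over $W_0$, and has log discrepancy less than $1$ for this pair. There are finitely many such divisors \cite[Proposition 2.36]{KM}. By \cite[Corollary 1.4.3]{BCHM} there is a birational morphism $g:W\to W_0$, with $W$ $\Q$-factorial, extracting exactly these. Then
$$K_W+cP_W=g^*(K_{W_0}+cP_{W_0})-\sum_E\big(1-\theta_{W_0,c}(\ord_E)\big)E,$$
so $\theta_{W,c}\ge\theta_{W_0,c}$. As $\theta_{W,c}=1$ on the extracted divisors, the first assertion follows. The identity in \eqref{eq:klt} also holds on $W$, and shows that $\Delta=c(P_W+k^{-1}\dv f)$ satisfies the second.
\end{proof}

We need one further lemma to control intersection numbers.

\begin{lemma}\label{lem:fujita}
Let $\pi_j:Y_j\to X$ be smooth models, and let $N_j\le\pi_j^*L$ be nef with $N_j^n\to\vol(L)$. Then $\pi_j^*K_X\cdot N_j^{n-1}\to K_X\cdot\langle L^{n-1}\rangle$. Moreover, as $s\to0^+$,
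$$\liminf_j\vol(N_j+sK_{Y_j})\ge\vol(L+sK_X)-o(s).$$
\end{lemma}

\begin{proof}
By (V4), for $s$ of either sign,
$$\vol(L+sK_X)\ge\vol(N_j+s\pi_j^*K_X)\ge N_j^n+ns\,\pi_j^*K_X\cdot N_j^{n-1}-Cs^2.$$
Let $j\to\infty$ and then $s\to0^\pm$. By (V1) this gives the first claim. The second follows from the same inequality, because $K_{Y_j}\ge\pi_j^*K_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:models}]
Take $c$ and $W$ as in Proposition \ref{prop:W}, and let $t\in[1/c,t_0]$. For $v=\ord_E$ we have
\begin{equation}\label{eq:can}
P(v)+t(\alpha(v)-1)=v(P_W+tK_W)+t\big(\theta_{W,1/t}(v)-1\big)\ge v(P_W+tK_W),
\end{equation}
with equality if $E\subset W$. By \eqref{eq:Rt}, $R_t=R(P_W+tK_W)$.

Now $P_W+tK_W\sim_\R t(K_W+(ct)^{-1}\Delta)$ is big, and the pair on the right is klt with big boundary. By \cite[Theorem 1.2 and Corollary 1.1.5]{BCHM} it has an ample model $W\dashrightarrow Z_t$, and only finitely many such maps occur for $t\in[1/c,t_0]$. The divisor $L_t=P_{Z_t}+tK_{Z_t}$ is ample, with $R(L_t)=R_t$ and $v(L_t)\le v(P_W+tK_W)$.

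All but finitely many $t$ in this interval share their model $Z$ with another value of $t$. For these, both $K_Z$ and $P_Z$ are $\R$-Cartier. For $v=\ord_E$, inequality \eqref{eq:can} then gives
$$tA_Z(v)=t\alpha(v)-v(L_t)+v(P_Z)\ge t\alpha(v)-v(P_W+tK_W)+P(v)\ge t.$$
So $Z$ has canonical singularities. As $c$ is arbitrary, the first two assertions follow.

It remains to check Definition \ref{def:approx}. By \eqref{eq:sandwich}, $v(L_t)=P_{L_t}(v)\le v(L+tK_X)$ for all $v$. Since $CL-K_X$ is big for some $C$, condition (i) holds with $\eps=Ct$. As $\vol(M_k)\to\vol(L)$, the inclusions \eqref{eq:sandwich} also give $L_t^n\to\vol(L)$.

Let $\pi:Y\to X$ be a smooth model dominating $W$ and $Z_t$. Then
\begin{equation}\label{eq:Y}
R(P_Y)=R(L),\qquad R(P_Y+tK_Y)=R(L_t).
\end{equation}
We have $K_{Z_t}\cdot L_t^{n-1}=K_Y\cdot L_t^{n-1}\ge\pi^*K_X\cdot L_t^{n-1}$. The right-hand side tends to $K_X\cdot\langle L^{n-1}\rangle$, by Lemma \ref{lem:fujita} applied to divisors linearly equivalent to $(1+Ct)^{-1}L_t$. In the other direction, \eqref{eq:rho} on $Y$ and Lemma \ref{lem:compare} give $\kappa(L_t)\le\kappa(L)/(1+t\kappa(L))$. Hence $\kappa(L_t)\to\kappa(L)$, which completes (ii).
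\end{proof}

\section{K-stability of the canonical models}

We now combine the two preceding sections.

\subsection{Convergence of thresholds}
We begin with upper semicontinuity, which holds for each measure separately.

\begin{proposition}\label{prop:usc}
For every approximation $(Z_j,L_j)$ and every divisorial measure $\mu$,
$$\|\mu\|_{L_j}\to\|\mu\|^\circ_L,\qquad\limsup_j\beta_{L_j}(\mu)\le\beta_L(\mu).$$
\end{proposition}

\begin{proof}
Rescaling a divisor rescales the norm and leaves $\beta$ unchanged. By Lemma \ref{lem:compare}, we may therefore replace $L_j$ by a nef divisor $N_j\le\pi_j^*L$ on a smooth model $\pi_j:Y_j\to X$, with $N_j^n\to\vol(L)$ and $\kappa(N_j)\to\kappa(L)$.

For $v=\ord_E$, put $b_j=v(L)-v(N_j)$. Nefness gives $b_j\ge v(\|L\|)$. On a fixed smooth model containing $E$ we have $\vol(L-b_jE)\ge N_j^n$. So $b_j\to v(\|L\|)$ by (V3), that is, $v(N_j)\to P(v)$. Also $\Psi(N_j)\to\Psi(L)$ by Lemma \ref{lem:compare}. The first claim now follows from \eqref{eq:Psi}. By Lemma \ref{lem:diff}, $J_{N_j}(\mu)$ is bounded.

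Fix a small $s>0$ and put $N_j'=N_j+sK_{Y_j}$. This is big for large $j$, by Lemma \ref{lem:fujita}. Corollary \ref{cor:tangent} with $r=\rho(N_j')$ reads
$$s\big(\beta_{N_j}(\mu)-\alpha(\mu)\big)\le\Psi(N_j')-\Psi(N_j)+nJ_{N_j}(\mu)\left(1+s\kappa(N_j)-\frac{\rho(N_j')}{\rho(N_j)}\right).$$
By Lemma \ref{lem:fujita} and $\kappa(N_j)\to\kappa(L)$, the upper limit of the last term is $o(s)$. Since $R(N_j')\subset R(L+sK_X)$, Lemmas \ref{lem:compare} and \ref{lem:fujita} give $\limsup_j\Psi(N_j')\le\Psi(L+sK_X)+o(s)$. Hence
$$\limsup_j\beta_{N_j}(\mu)\le\alpha(\mu)+\frac{\Psi(L+sK_X)-\Psi(L)}s+o(1).$$
By \eqref{eq:Psi}, the right-hand side tends to $\beta_L(\mu)$ as $s\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:usc} gives $\limsup_j\sigma(Z_j,L_j)\le\beta_L(\mu)/\|\mu\|_L^\circ$ for every $\mu$. This proves the first assertion.

Suppose $\sigma=\sigma(X,L)\ge0$. For each $t$, choose $Y$ as in \eqref{eq:Y}. By Lemma \ref{lem:compare}, the divisors $P_Y$ and $P_Y+tK_Y$ have the same invariants as $L$ and $L_t$ respectively. Theorem \ref{thm:flow} applied to $(Y,P_Y)$ gives
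$$\sigma(Z_t,L_t)\ge\frac\sigma{1+t\sigma}-n^22^n\left(\frac{\kappa(L)}{1+t\kappa(L)}-\kappa(L_t)\right).$$
The right-hand side tends to $\sigma$, by Theorem \ref{thm:models}. Together with the first assertion, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ytd}]
If such an approximation exists, then $\sigma(X,L)>0$ by Theorem \ref{thm:main}. Conversely, suppose $\sigma(X,L)>0$. Choose $t_j\to0$ with $Z_{t_j}$ canonical and $\sigma(Z_{t_j},L_{t_j})>\frac12\sigma(X,L)$. By Theorem \ref{thm:known} this inequality persists for ample $\Q$-divisors $L_j$ close to $L_{t_j}$. We take $L_{t_j}-L_j$ ample, and so small that $(Z_{t_j},L_j)$ is still an approximation. Theorem \ref{thm:known} then provides the metrics.
\end{proof}

\subsection{Finite generation}
As in Xu's argument \cite{Xu}, we turn a valuative inequality into a klt boundary and apply \cite{BCHM}. In our setting the inequality is Proposition \ref{prop:base}.

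\begin{proof}[Proof of Theorem \ref{thm:fg}]
Suppose $\beta_L\ge\eps\|\cdot\|_L$ with $\eps>0$. Let $c_1>0$ be a real number with $K_X+c_1L$ big, and put
$$\theta(v)=A_X(v)-c_1v(\|L\|)+v(\|K_X+c_1L\|).$$
Proposition \ref{prop:base} with $t=1/c_1$ gives $\theta(v)\ge\eps\,v(\|L\|)$. Trivially $\theta(v)\ge A_X(v)-c_1v(\|L\|)$. A convex combination of these inequalities gives $\theta\ge\eps(c_1+\eps)^{-1}A_X$. By Lemma \ref{lem:mult}(ii), there is thus an effective $\Gamma\sim_\Q L$ with
$$A_X(v)-c_1v(\Gamma)+v(\|K_X+c_1L\|)>0\qquad\text{for all }v.$$

On a log resolution $\pi:Y\to X$ of $\Gamma$, write $\pi^*(K_X+c\Gamma)=K_Y+B_c$. Each coefficient $b_E$ of $B_{c_1}$ is less than $1+s_E$, where $s_E=\ord_E(\|K_X+c_1L\|)$. Define a $\Q$-divisor $N=\sum n_EE$ by taking $n_E=0$ if $b_E<1$, and $b_E-1<n_E<\min\{b_E,s_E\}$ otherwise. Let $B_c^+$ be obtained from $B_c$ by deleting its negative coefficients.

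For $c$ near $c_1$, the pair $(Y,B_c^+-N)$ is klt. Asymptotic vanishing orders are continuous on the big cone, so $N$ lies below the negative part of $\pi^*(K_X+c\Gamma)$. As $B_c^+-B_c$ is effective and exceptional,
$$R(K_Y+B_c^+-N)=R(K_X+c\Gamma).$$
By \cite[Theorem 1.2 and Corollary 1.1.5]{BCHM}, this ring is finitely generated for rational $c$, and only finitely many ample models occur for $c$ near $c_1$. Each model $Z$ carries a klt boundary. The map $X\dashrightarrow Z$ is a birational contraction, under which $K_X+cL$ becomes ample. If $Z$ occurs for two values of $c$, then $K_Z$ is $\Q$-Cartier, and so $Z$ is klt. The ample model of $L+tK_X$ is therefore klt for all rational $t$ outside a locally finite set.

Finally, $\sigma(X,L)\ge\eps$, and $\kappa$ is continuous on the big cone. So Theorem \ref{thm:flow} gives $\sigma(X,L+tK_X)>0$ for all small $t>0$. By Lemma \ref{lem:compare} a klt ample model has the same threshold, and Theorem \ref{thm:known} gives the metric.
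\end{proof}

We end by showing that one cannot take $t=0$ in Theorem \ref{thm:fg}.

\begin{example}\label{ex}
Let $C$ be a curve of genus at least four with an involution $\iota$ whose quotient is elliptic. The symmetric square $X$ of $C$ is a minimal surface of general type. It contains the smooth elliptic curve $E=\{x+\iota(x)\}$, which is not contracted by the Abel--Jacobi map. Hence some $N\in\operatorname{Pic}^0(X)$ has nontorsion restriction to $E$. The line bundle $L=K_X+E+N$ is nef and big, and $L|_E\cong N|_E$. It is not semiample, so its section ring is not finitely generated \cite[Theorem 2.3.15]{Laz}.

Since $L\cdot E=0$, we have $R(L+sE)=R(L)$ for $s\ge0$. Thus $\nabla_E\|\mu\|_L=\mu(E)$ by Lemma \ref{lem:compare}. As $K_X\equiv L-E$ and $(X,E)$ is log canonical,
$$\beta_L(\mu)=A_X(\mu)-\mu(E)+\|\mu\|_L\ge\|\mu\|_L.$$
So $(X,L)$ is uniformly K-stable.
\end{example}

\end{document}
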